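\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\LL}{\mathcal L}
\newcommand{\Nm}{\mathbf N}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ov}{\overline}
\newcommand{\ph}{\varphi}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fq}{\mathfrak q}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newenvironment{rems}{\vspace{3mm}\noindent{\bf Remarks.}}{\vspace{3mm}}

\title[Central values of Hecke $L$-functions]{Central values of Hecke $L$-functions and division towers of CM elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

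\begin{document}

\begin{abstract}
We prove that the central $L$-value of a Hecke character of an imaginary quadratic field vanishes only when the functional equation forces it to, provided the level exceeds an absolute power of the weight times the radical of the level. In weight two these values are sums of division values of the Weierstrass zeta-function. They control the ranks of CM elliptic curves in division towers, uniformly in the tower.
\end{abstract}

\maketitle

\section{Nonvanishing}

This section contains two nonvanishing theorems and their proofs. Section 2 connects them with Polishchuk's series for the Weierstrass zeta-function and with Mordell--Weil groups.

\subsection{Hecke characters}

Let $K\subset\C$ be an imaginary quadratic field with ring of integers $\OO$, discriminant $-\Delta$ and class number $h$. We write $\Nm$ for the norm. A Hecke character $\ph$ of conductor $\ff$ has {\it type} $k$ if
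$$\ph((\alpha))=\epsilon(\alpha)(\alpha/|\alpha|)^k$$
for a character $\epsilon$ of $(\OO/\ff)^\times$. We put $\ph(\fa)=0$ if $\fa$ is not prime to $\ff$.

Suppose that $k$ is odd and positive. Then $f_\ph=\sum_{\fa}\ph(\fa)\Nm\fa^{k/2}e^{2\pi i\Nm\fa\, z}$ is a newform of weight $k+1$ and {\it level} $N=\Delta\Nm\ff$, and every CM newform of even weight arises in this way. The functional equation relates $L(s,\ph)=\sum\ph(\fa)\Nm\fa^{-s}$ to $L(1-s,\ov\ph)$, with a root number $W(\ph)$. We call $\ph$ {\it self-dual} if $\ph(\ov\fa)=\ov{\ph(\fa)}$ for all $\fa$. We call it {\it forced} if it is self-dual and $W(\ph)=-1$, in which case $L(\frac12,\ph)=0$. Let $S$ be the set of primes dividing $6N$, and let $P$ be their product.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $\ph$ be a Hecke character of odd type $k\ge1$ of any imaginary quadratic field, and suppose that $N\ge(kP)^C$.

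\noindent{\rm (a)} If $\ph$ is not forced, then $L(\frac12,\ph)\ne0$.

\noindent{\rm (b)} If $\ph$ is forced and $k=1$, then $L'(\frac12,\ph)\neq0$.
\end{thm}

In particular, among the CM newforms of a given even weight whose level is supported on a given finite set of primes, only finitely many have an unforced central zero. For fixed $K$ and $S$, the self-dual case in weight two is due to Rohrlich \cite{R1} and Jia \cite{J}. Earlier work is discussed in the remarks after the proof.

We will use the standard series obtained by splitting the Mellin integral of $f_\ph$. For every $X>0$,
\begin{equation}\label{afe}
L(\tfrac12,\ph)=\sum_{\fa}\frac{\ph(\fa)}{\Nm\fa^{1/2}}V\Big(\frac{\Nm\fa}X\Big)
+W(\ph)\sum_{\fa}\frac{\ov{\ph(\fa)}}{\Nm\fa^{1/2}}V\Big(\frac{X\Nm\fa}N\Big),
\end{equation}
where $V(y)=\Gamma(\frac{k+1}2,2\pi y)/\Gamma(\frac{k+1}2)$. The function $V$ is positive and decreasing, and it satisfies $0\le1-V(y)\le2\pi y$ and $V(y)\le2e^{-\pi y/k}$.

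Suppose that the theorem is false. Then there is a sequence of counterexamples $(K,\ph)$ with $N\to\infty$ and $kP=N^{o(1)}$. Until the end of \S\ref{proof} we work along this sequence. We write $A\prec B$ if $|A|\le N^{o(1)}B$, uniformly in all other parameters. Thus $k$, $\Delta$, $h$, $P$ and $2^{|S|}$ are all $\prec1$. There are $O(X\log2X)$ ideals of norm $\le X$. Only $\prec1$ ideals of norm $\le N^2$ are supported on $S$, since for every $\varepsilon>0$ their number is at most $N^{2\varepsilon}(1-2^{-\varepsilon})^{-2|S|}$.

\subsection{Conjugates and root numbers}

We also view Hecke characters as characters of the idele class group. For $p\in S$ put $K_p=K\otimes\Q_p$, $\OO_p=\OO\otimes\Z_p$ and $U_p=1+p^2\OO_p$. Let $\ph_p$ be the component of $\ph$ on $K_p^\times$. Let $e_p$ be the standard additive character of $\Q_p$, with kernel $\Z_p$. The logarithm is an isometric isomorphism $U_p\to p^2\OO_p$, so we can choose $\beta_p\in K_p$ with
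\begin{equation}\label{beta}
\ph_p(x)=e_p(\Tr(\beta_p\log x))\qquad(x\in U_p).
\end{equation}
Let $n_p\ge m_p\ge0$ be the least nonnegative integers such that $p^{n_p}\beta_p\in\OO_p$ and $p^{m_p}\Tr\beta_p\in\Z_p$. Put
$$q=q(\beta)=\prod_{p\in S}p^{n_p},\qquad M=M(\beta)=\prod_{p\in S}p^{m_p}.$$
By (\ref{beta}), $\ff$ divides $P^2q$ and $q$ divides $P^2N$. Hence
\begin{equation}\label{sizes}
N^{1/2}\prec q,\qquad M\le q\prec N.
\end{equation}
The number $M$ measures how far $\ph$ is from being self-dual.

\begin{lem}\label{conj}
There are a character $\chi$ of finite order, unramified outside $S$, and a positive integer $c\prec1$ divisible by $\prod_{p\in S}p^{20}(p^2-1)$, with the following properties. We have $\chi_p=\ph_p$ on $U_p$ for $p\in S$. If $\eta=\chi^c$, then $f_{\ph\eta^u}$ is a Galois conjugate of $f_\ph$ for every $u\in\Z$.
\end{lem}

\begin{proof}
The group $\OO^\times$ injects into $(\OO/3)^\times$, whose order divides $24$. So there is a character $\ph_0$ of type $k$ and conductor dividing $3$, and the numbers $\ph_0(\fa)\Nm\fa^{k/2}$ generate a field $F$ of degree at most $h$ over $K(\mu_{24})$. Put $\chi=\ph/\ph_0$, and let $n$ be its order. The group $\operatorname{Gal}(F(\mu_n)/F)$ has index $d\le16h$ in $(\Z/n)^\times$, and it contains all $d$-th powers.

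Take $c=4dh\prod_{p\in S}p^{20}(p^2-1)$. Then $4d\ell$ divides $c$ for every prime $\ell\mid n$, so $1+cu$ is a $d$-th power in $(\Z/n)^\times$. The corresponding automorphism over $F$ takes $f_\ph$ to $f_{\ph\eta^u}$.
\end{proof}

All the characters $\ph\eta^u$ therefore have conductor $\ff$. The vanishing of the central value of a newform of even weight is preserved by Galois conjugation (Shimura \cite[Theorem 1]{Sh}). The same holds for the central derivative when the weight is two, the nebentypus is trivial and the sign is $-1$ (Gross--Zagier \cite[V, Corollary 1.3]{GZ}). Thus $L(\frac12,\ph\eta^u)=0$ for all $u$. If $\ph$ is a counterexample to (b), then also $L'(\frac12,\ph\eta^u)=0$ for all $u$.

We write $\mathbb E_u$ for the mean of a periodic function of $u\in\Z$.

\begin{lem}\label{root}
{\rm (a)} For every root of unity $\zeta$ we have $\mathbb E_u\,\zeta^uW(\ph\eta^u)\prec M^{-1/2}$.

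\noindent{\rm (b)} There is a root of unity $\lambda$ such that $W(\ph\eta^{Mj})=W(\ph)\lambda^{Mj}$ for all $j\in\Z$.
\end{lem}

\begin{proof}
Put $t=1+cu$ and $g(t)=t-1-t\log t$. We first show that
\begin{equation}\label{W}
W(\ph\eta^u)=W(\ph)\,\lambda^u\prod_{p\in S}e_p\big(g(t)\Tr\beta_p\big)
\end{equation}
for some root of unity $\lambda$. We use the local constants of \cite[\S3.2]{T}. Those at infinity and outside $S$ do not depend on $u$.

Let $v$ lie above $p\in S$, and normalize the valuation by $v(p)=1$. Write $\beta$ for the component of $\beta_p$ at $v$, and put $\psi=e_p\circ\Tr_{K_v/\Q_p}$. It is enough to show that the local constant of $\ph\eta^u$ is that of $\ph$ multiplied by $\lambda_v^u\psi(\beta g(t))$, for a root of unity $\lambda_v$.

If $v(\beta)>-10$, then $\chi_v$ is trivial on $1+p^{10}\OO_v$. Hence $\eta_v$ is unramified, and $\psi(\beta g(t))=1$. The claim is then the formula for an unramified twist.

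Now let $v(\beta)\le-10$. The different $\mathfrak D_v$ has valuation at most $\frac32$, and the conductor of $\ph_v$ is $(\beta\mathfrak D_v)^{-1}$. Up to a positive factor depending only on the conductor, the local constant is
$$\ph_v(\beta)^{-1}\int_{\OO_v^\times}\ph_v(x)^{-1}\psi(\beta x)\,dx .$$
Replacing $x$ by $x(1+y)$, with $y\in p^{-3}(\beta\mathfrak D_v)^{-1}$, multiplies the integrand by $\psi(\beta(x-1)y)$. Averaging over $y$ therefore restricts the integral to $1+p^3\OO_v$.

On this set put $x=e^y$ and $e^y-1-y=w^2/2$, where $w=y(1+y/3+\dots)^{1/2}$. As a series in $y/p^3$, the square root has coefficients in $\Z_p$ tending to zero and is $\equiv1\bmod p$. So $y\mapsto w$ is an isometry of $p^3\OO_v$ onto itself, and the expression above becomes
$$\ph_v(\beta)^{-1}\psi(\beta)\int_{p^3\OO_v}\psi(\beta w^2/2)\,dw.$$
For $\ph\eta^u$ the parameter $\beta$ is replaced by $t\beta$. The integral does not change, because $t$ is a square in $\Z_p^\times$. Since $(\ph\eta^u)_v(t)=\psi(t\beta\log t)$, the factor in front is multiplied by $\eta_v(\beta)^{-u}\psi(\beta g(t))$. This proves (\ref{W}).

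For $s\in p^2\Z_p$ we have $g(t+s)\equiv g(t)-s\log t$ modulo $\frac12s^2\Z_p$. Taking $t=1$ and $s=cMj$ gives (b).

For (a), put $Q=\prod p^{\lceil m_p/2\rceil}$, replace $u$ by $u+Qj$, and average over $j$. The result is zero unless
$$\prod_{p\in S}e_p\big(cQ\log(1+cu)\Tr\beta_p\big)=(\lambda\zeta)^Q.$$
The factors on the left have coprime orders, so this equation determines each of them. Hence any two solutions $u,u'$ satisfy $M\mid c^2Q(u-u')$. The solutions thus have density at most $c^2Q/M\prec M^{-1/2}$.
\end{proof}

\subsection{Ideals in the kernel of a character}

An ideal is {\it primitive} if it is not divisible by a rational integer greater than $1$. In the next lemma $\beta$ is arbitrary.

\begin{lem}\label{count}
Let $\xi$ be a character of finite order, unramified outside $S$, such that $\xi_p(x)=e_p(\Tr(\beta_p\log x))$ on $U_p$ for $p\in S$. Let $X\ge1$, and let $\zeta$ be a root of unity. Consider the ideals $\fa$ prime to $P$ with $\Nm\fa\le X$ and $\xi(\fa)=\zeta$.

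\noindent{\rm (a)} If $M(\beta)=1$, the number of primitive ones is $\prec1+X/q(\beta)$.

\noindent{\rm (b)} Their total number is $\prec X/q(\beta)+X^{1/2}M(\beta)^{-1/14}+M(\beta)^{1/2}$.
\end{lem}

\begin{proof}
When working at a prime $p$ we omit the subscript from $\beta_p$, $n_p$ and $m_p$. For $j\ge0$ put
$$\Lambda_j=\{w\in\OO_p:\Tr(\beta w)\in p^{-j}\Z_p\}.$$
The different divides $p^2$, so $\OO_p/\Lambda_j$ is cyclic of order at least $p^{n-j-2}$. It follows that
\begin{equation}\label{det}
w\ov{w'}-\ov ww'\in p^{n-j-2}\OO_p\qquad(w,w'\in\Lambda_j).
\end{equation}
Let $H_p$ be the group of $x\in U_p$ with $\log x\in\Lambda_0$.

There are $\prec1$ ray classes modulo $P^2$, so we may count within one of them. Fix one of our ideals $\fa_0$ in this class. The others have the form $x\fa_0$, with $x\in\fa_0^{-1}$, $x\in U_p$ for all $p\in S$, and $\prod_p\xi_p(x)=1$. These factors have coprime orders, so $x\in H_p$ for all $p\in S$. Give the lattice $\fa_0^{-1}$ the Euclidean norm $\|x\|=\Nm(x\fa_0)^{1/2}$. Its minimum is at least $1$, and its covolume is $\sqrt\Delta/2$. We have to count points with $\|x\|\le R=X^{1/2}$.

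(a) Let $x,x'$ give distinct primitive ideals. Then they are not proportional over $\mathbb R$. Both $1$ and $\log(x'/x)$ lie in $\Lambda_0$, so (\ref{det}) gives $x'\ov x-x\ov{x'}\in p^{n-2}\OO_p$. The determinant of $x,x'$ in a basis of $\fa_0^{-1}$ is therefore at least $q(\beta)/P^4$ in absolute value. So the lines through $x$ and $x'$ make an angle of at least $q(\beta)/(2P^4X)$, and (a) follows.

(b) Put $i=i_p=\lceil m/2\rceil+2$ and $Q=\prod p^{i_p}$, so that $M(\beta)^{1/2}\le Q\prec M(\beta)^{1/2}$. Sort the points into classes modulo $Q\fa_0^{-1}$. Since $i\le n+2$, the image of $\Lambda_0$ in $\OO_p/p^i$ has at most $p^{i+4}$ elements. So at most $P^4Q$ classes occur. Choose a point $x$ in each.

We claim that if $z\in H_p$ and $z\equiv1\bmod p^i$, then $z-1\in\Lambda_0$. Indeed, put $y=\log z\in p^i\OO_p\cap\Lambda_0$. The quadratic equation for $y$ gives $y^j\in p^{i(j-1)}\Z_p\,y+p^{ij}\Z_p$. Hence $\Tr(\beta y^j)\in p^j\Z_p$ for $j\ge2$, and the claim follows from the exponential series. The class of $x$ is therefore contained in $x+L_x$, where
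$$L_x=\{\gamma\in Q\fa_0^{-1}:\gamma/x\in\Lambda_0\text{ at every }p\in S\}.$$
This lattice has covolume at least $q(\beta)Q/(2P^2)$, and its minimum $\mu_x$ is at least $Q$. So the number of points in the class is
\begin{equation}\label{class}
O\Big(\frac{P^2R^2}{q(\beta)Q}+\frac R{\mu_x}+1\Big).
\end{equation}

Next we bound the number of classes with $\mu_x\le QY$, where $Y\ge1$. For such a class, $Q\gamma\in L_x$ for one of the $O(Y^2)$ vectors $\gamma\in\fa_0^{-1}$ with $0<\|\gamma\|\le Y$. Suppose that $x$ and $x'$ have the same $\gamma$. Put $\nu=v_p(\|\gamma\|^2)$ and $y=\log(x'/x)\in\Lambda_0$. Both $\gamma/x$ and $\gamma/x'$ lie in $\Lambda_i$, so (\ref{det}) gives
$$y-\ov y\in p^{n-i-2-\nu}\OO_p.$$
From $2y=\Tr y+(y-\ov y)$ we then get $\Tr y\cdot\Tr\beta\in p^{-i-2-\nu}\Z_p$. If $m>0$, these two relations show that
$$y\in p^{m-i-3-\nu}\OO_p\subset p^{i-8-\nu}\OO_p.$$
If $m=0$ this conclusion is trivial. Hence a given $\gamma$ belongs to at most $\prod p^{16+2\nu}\le P^{16}Y^4$ classes, and there are $\prec Y^6$ classes with $\mu_x\le QY$.

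Summing (\ref{class}) over all classes gives a total of $\prec R^2/q(\beta)+R/Y+RY^6/Q+Q$. Now take $Y=Q^{1/7}$.
\end{proof}

We return to the $\beta$ of (\ref{beta}). For $1\le X\le N^2$ we have
\begin{equation}\label{kernel}
\#\{\fa\text{ prime to }\ff:\ \Nm\fa\le X,\ \eta(\fa)=1\}\prec X^{9/20}+X^{1/2}M^{-1/14}+X/q.
\end{equation}
To see this, fix the part of $\fa$ supported on $S$, for which there are $\prec1$ choices. Apply Lemma \ref{count}(b) to $\eta^d$, whose parameter is $cd\beta$. If $M\le X^{3/4}$ take $d=1$. Otherwise take a divisor $d$ of $M$ with $X^{3/4}/P\le M/d\le X^{3/4}$. In the second case the lemma gives $X^{1/4}+X^{25/56}+X^{3/8}$.

\subsection{Proof of Theorem \ref{main}}\label{proof}

After passing to a subsequence we may assume that either $M\ge N^\theta$ for a fixed $\theta>0$, or $M\prec1$.

\medskip\noindent{\bf Case 1: $M\ge N^\theta$.}
Put $X=NM^{-1/2}$ and $T=M^{1/8}$. For each ideal $\fd$ with $\Nm\fd\le T$, write (\ref{afe}) for $\ph\eta^u$ with $X/\Nm\fd$ in place of $X$. Multiply it by $\mu(\fd)(\ph\eta^u)(\fd)\Nm\fd^{-1/2}$, where $\mu$ is the M\"obius function. Then sum over $\fd$ and average over $u$. The left side is zero.

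By Lemma \ref{root}(a), the second series contributes
$$\prec M^{-1/2}\sum_{\Nm\fd\le T}\Nm\fd^{-1/2}(M^{1/2}\Nm\fd)^{1/2}\prec M^{-1/8}.$$
The first series contributes
$$\sum_{\eta(\fb)=1}\frac{\ph(\fb)}{\Nm\fb^{1/2}}V\Big(\frac{\Nm\fb}X\Big)\sum_{\fd\mid\fb,\ \Nm\fd\le T}\mu(\fd).$$
The inner sum vanishes for $1<\Nm\fb\le T$, and it is $\prec1$ for $\Nm\fb\le N^2$. Larger $\fb$ are negligible. By (\ref{kernel}), (\ref{sizes}) and dyadic summation, the terms with $\fb\ne\OO$ add up to
$$\prec T^{-1/20}+M^{-1/14}+X^{1/2}/q\prec M^{-1/160}.$$
So the remaining term $V(1/X)$ tends to $0$. But $X\to\infty$ by (\ref{sizes}), so $V(1/X)\to1$. This is a contradiction.

\medskip\noindent{\bf Case 2: $M\prec1$.}
In this case both series in (\ref{afe}) have main terms, and we have to separate them.

\smallskip\noindent{\it Step 1: the anticyclotomic conjugates.}
For $m\ge1$ put $\kappa(m)=\ph((m))$. By (\ref{beta}), $\kappa$ is a Dirichlet character to a modulus $r$ dividing $P^2M$. It is odd because $k$ is odd. The classical bound $|L(1,\kappa)|\gg1/r$ gives $L(1,\kappa)^{-1}\prec1$.

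For $x\in\Z_p^\times$ we have $x^c\in U_p$, so $\eta_p^M(x)=e_p(M\Tr\beta_p\log x^c)=1$. Hence $\eta^M$ is trivial on the ideles of $\Q$. Put $\rho=\eta^{2M}$ and $\omega=\lambda^{2M}$. By Lemma \ref{root}(b),
$$W(\ph\rho^j)=W(\ph)\omega^j.$$
If $\ph$ is self-dual, then so is $\ph\eta^M$. In that case $\lambda^M=\pm1$ and $\omega=1$.

Apply Lemma \ref{count}(a) to $\rho$, after fixing the part of the ideal supported on $S$. With (\ref{sizes}) it gives, for $X\le N^2$ and every $\zeta$,
\begin{equation}\label{prim}
\#\{\fc\text{ primitive and prime to }\ff:\ \Nm\fc\le X,\ \rho(\fc)=\zeta\}\prec1+XN^{-1/2}.
\end{equation}
Let $\PP(\zeta)$ be this set for $X=N^{1/8}$. It has $\prec1$ elements.

Let $n(\fd,\fc)\le\Nm\fd$ be the least positive integer $n$ such that $\fd\mid n\fc$. For $\Nm\fd\le N^{1/100}$ put
$$\Sigma_\ph(\zeta,\fd)=\sum_{\fd\mid\fb,\ \rho(\fb)=\zeta}\frac{\ph(\fb)}{\Nm\fb^{1/2}}V\Big(\frac{\Nm\fb}{N^{1/2}\Nm\fd}\Big),\qquad
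G_\ph(\zeta,\fd)=\sum_{\fc\in\PP(\zeta)}\frac{\ph(\fc)}{\Nm\fc^{1/2}}\,\frac{\kappa(n(\fd,\fc))}{n(\fd,\fc)}.$$
We claim that
\begin{equation}\label{eval}
\Sigma_\ph(\zeta,\fd)-L(1,\kappa)G_\ph(\zeta,\fd)\prec N^{-1/16},
\end{equation}
and likewise for $\ov\ph$ and $\ov\kappa$.

To prove this, write $\fb=mn\fc$, with $\fc$ primitive and $n=n(\fd,\fc)$. Then $\rho(\fb)=\rho(\fc)$. The terms with $\Nm\fb>N^{0.52}$ are negligible. By (\ref{prim}), the other terms with $\Nm\fc>N^{1/8}$ contribute $\prec N^{-1/16}$. For $\fc\in\PP(\zeta)$, the number $y=n^2\Nm\fc/(N^{1/2}\Nm\fd)$ is at most $N^{-1/3}$, and
$$\sum_{m\ge1}\frac{\kappa(m)}mV(m^2y)=L(1,\kappa)+O(ry^{1/3}).$$
Here we used $1-V(m^2y)\le2\pi m^2y$ for $m\le y^{-1/3}$, and partial summation for larger $m$. This proves (\ref{eval}).

\smallskip\noindent{\it Step 2: separation of the two series.}
Suppose that $\ph$ is not forced, and put $T=N^{1/200}$. We show that
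\begin{equation}\label{G}
G_\ph(1,\fd)\prec N^{-1/16}\qquad(\Nm\fd\le T).
\end{equation}
We may assume that $\fd$ is prime to $\ff$, since otherwise $G_\ph(1,\fd)=0$. Write (\ref{afe}) for $\ph\rho^j$ with $X=N^{1/2}$, multiply by $(\ph\rho^j)(\fd)\Nm\fd^{-1/2}$, and average over $j$. With $\zeta=\omega\rho(\fd)$ and $b=W(\ph)\ph(\fd)\Nm\fd^{-1/2}$, we obtain
\begin{equation}\label{first}
\Sigma_\ph(1,\fd)+b\,\Sigma_{\ov\ph}(\zeta,\OO)=0.
\end{equation}
If $\ph$ is self-dual, then $W(\ph\rho^j)=1$, and the substitution $\fa\mapsto\ov\fa$ identifies the two series in (\ref{afe}). So the two terms of (\ref{first}) are equal, and (\ref{G}) follows from (\ref{eval}).

If $\ph$ is not self-dual, there is an ideal $\fa$ prime to $P$ with $\kappa(\Nm\fa)\ne1$. Every prime $\ell\equiv\Nm\fa\bmod P^3M$ splits in $K$ and satisfies $|\kappa(\ell)-1|\ge1/r$. Let $B$ be the set of primes that divide $\Nm\fd$ or the norm of a member of $\PP(1)\cup\PP(\zeta)$. Then $|B|\prec1$.

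Choose a prime $\ell_0\prec1$ with $\ell_0>P+|B|+1$. By Linnik's theorem, each of the $\ell_0-1$ unit classes modulo $\ell_0P^3M$ above $\Nm\fa$ contains a prime $\ell\prec1$. One of these primes, $\ell=\fq\ov\fq$, is not in $B$.

Write (\ref{first}) for $\fd\fq$, and multiply the summation variable in its second term by $\ov\fq$. Since $\rho(\fq\ov\fq)=1$ and $\ph(\fq\ov\fq)=\kappa(\ell)$, this gives
\begin{equation}\label{second}
\Sigma_\ph(1,\fd\fq)+b\,\kappa(\ell)\,\Sigma_{\ov\ph}(\zeta,\ov\fq)=0.
\end{equation}
Because $\ell\notin B$, we have
$$G_\ph(1,\fd\fq)=\frac{\kappa(\ell)}\ell\,G_\ph(1,\fd),\qquad
G_{\ov\ph}(\zeta,\ov\fq)=\frac{\ov{\kappa(\ell)}}\ell\,G_{\ov\ph}(\zeta,\OO).$$
Subtract (\ref{first}) from $\ell$ times (\ref{second}), and use (\ref{eval}). The main terms for $\ov\ph$ cancel, which leaves $(\kappa(\ell)-1)L(1,\kappa)G_\ph(1,\fd)\prec N^{-1/16}$. This proves (\ref{G}).

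\smallskip\noindent{\it Step 3: ideals with few prime factors.}
Let $2\le U\le2N^{1/8}$ and $w\ge1$. Let $A$ be the set of $\fc\in\PP(\zeta)$ that are prime to $P$, have norm $\le U$, and have at most $w$ prime factors counted with multiplicity. We claim that
\begin{equation}\label{few}
|A|\le U^{o(1)}(\log N)^w,
\end{equation}
where $o(1)\to0$ as $N\to\infty$, uniformly in $U$, $w$ and $\zeta$.

All prime factors of these ideals are split. Above each split rational prime choose one of the two prime ideals at random. For some choice, at least $2^{-w}|A|$ members of $A$ are products of chosen primes.

Put $j=\lfloor\log N/(3\log U)\rfloor$. A product of $j$ such members is primitive, has norm $\le N^{1/3}$, and has $\rho$-value $\zeta^j$. By (\ref{prim}) there are $\prec1$ possible products. Each has at most $j^{jw}$ ordered factorizations into $j$ ideals. So $|A|\le N^{o(1)/j}(2j)^w$, which gives (\ref{few}).

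Put $z=(\log N)^4$, and let $\Pi$ be the product of the primes that are $\le z$ or lie in $S$. Taking $w=\log U/\log z$ in (\ref{few}) and summing over dyadic $U\ge z$, we find
\begin{equation}\label{rough}
\sum_{\fc\in\PP(\zeta),\ \fc\ne\OO,\ (\fc,\Pi)=1}\Nm\fc^{-1/2}=O(z^{-1/6})
\end{equation}
uniformly in $\zeta$.

\smallskip\noindent{\it Step 4: the sieve.}
For $\fc\in\PP(1)$, and with $n=n(\fd,\fc)$, put
$$D_\fc(s)=\sum_{\fd\mid\Pi}\mu(\fd)\frac{\kappa(n)}n\Big(\frac{\Nm\fd}{n^2}\Big)^s.$$
This is a product of local factors over the primes $\ell\mid\Pi$. If $\ell\nmid\Nm\fc$, the factor has value $1-\kappa(\ell)/\ell$ and derivative $O(\ell^{-1}\log\ell)$ at $s=0$. If $\ell\mid\Nm\fc$, it has value $0$ and derivative $O(\log\ell)$. Put $D=\prod_{\ell\mid\Pi}(1-\kappa(\ell)/\ell)$, so that $D^{-1}\prec1$.

Since $\sum_{\ell\le z}\ell^{-7/8}=O(\sqrt{\log N})$, we have
$$\sum_{\fd\mid\Pi}\frac{\Nm\fd^{1/16}}{n(\fd,\fc)}\le\prod_{\ell\mid\Nm\fc}4\ell^{1/8}\prod_{\ell\mid\Pi}(1+3\ell^{-7/8})\prec\Nm\fc^{1/8}.$$
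So the terms with $\Nm\fd>T$ contribute $\prec T^{-1/32}\Nm\fc^{1/8}$ to both $D_\fc(0)$ and $D'_\fc(0)$.

Multiply (\ref{G}) by $\mu(\fd)$, and sum over $\fd\mid\Pi$ with $\Nm\fd\le T$. We get
$$\sum_{\fc\in\PP(1)}\frac{\ph(\fc)}{\Nm\fc^{1/2}}D_\fc(0)\prec TN^{-1/16}+T^{-1/32}\prec T^{-1/32}.$$
By (\ref{rough}) the left side is $D(1+o(1))$. This contradiction proves (a).

\smallskip\noindent{\it Step 5: the derivative.}
Let $\ph$ be forced, with $k=1$. Then all $\ph\rho^j$ are forced, and
$$0=L'(\tfrac12,\ph\rho^j)=2\sum_\fa\frac{(\ph\rho^j)(\fa)}{\Nm\fa^{1/2}}V_1\Big(\frac{\Nm\fa}{N^{1/2}}\Big),\qquad V_1(y)=\int_y^\infty e^{-2\pi t}\frac{dt}t.$$
So $\Sigma_\ph(1,\fd)$ vanishes when $V$ is replaced by $V_1$. The Mellin transform of $V_1$ is $(2\pi)^{-s}\Gamma(1+s)/s^2$. Shifting the contour to $\operatorname{Re}s=-\frac14$ gives
$$\sum_{m\ge1}\frac{\kappa(m)}mV_1(m^2y)=L(1,\kappa)\big(\LL-\log(N^{1/2}y)\big)+O(ry^{1/4}),$$
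where
$$\LL=\log\frac{N^{1/2}}{2\pi}+\Gamma'(1)+2\frac{L'}L(1,\kappa)\prec1.$$
Here $\kappa$ is induced by the quadratic character $\epsilon_K$ of $K$. The Hadamard product gives $\frac{L'}L(1,\epsilon_K)\ge-\frac12\log\Delta-O(1)$. Hence $\LL\ge(\frac12-o(1))\log N$.

Use this evaluation of the sum over $m$ in the proof of (\ref{eval}), and sum over $\fd$ as in Step 4. The result is
\begin{equation}\label{der}
\sum_{\fc\in\PP(1)}\frac{\ph(\fc)}{\Nm\fc^{1/2}}\Big((\LL-\log\Nm\fc)D_\fc(0)+D'_\fc(0)\Big)\prec T^{-1/32}.
\end{equation}
We have $\sum_{\ell\mid\Pi}\ell^{-1}\log\ell=o(\log N)$. So by (\ref{rough}), the ideals $\fc$ prime to $\Pi$ contribute $D\LL(1+o(1))$.

Every other nonzero term has $\fc=\fq^a\fc'$, where $\fq$ lies above a prime $\ell\mid\Pi$ and $\fc'$ is prime to $\Pi$. Such a term is $O(|D|\Nm\fc^{-1/2}\log\ell)$. For fixed $\fq^a$, the sum of $\Nm\fc'^{-1/2}$ is $O(1)$ by (\ref{rough}). So the terms with $a\ge2$ or $\ell\in S$ contribute $O(|D|(\log z+\log P))$.

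For the remaining $\fc$ apply (\ref{few}) with $w=1+\log U/\log z$. The number of them with norm $\le U$ is $O(\min(U\log2U,\,U^{1/3}\log N))$. They therefore contribute $O(|D|(\log N)^{3/4}(\log z)^2)$.

The left side of (\ref{der}) is thus $D\LL(1+o(1))$. This contradiction proves (b). \qed

\begin{rems}
1. Averaging over Galois conjugates is Rohrlich's method. He applied it to anticyclotomic twists in \cite{R1} and to Dirichlet twists in \cite{R2}, and he studied division towers in \cite{R3}. Jia \cite{J} extended \cite{R1} to arbitrary class number. The boundedness of the rank of a CM elliptic curve in each single non-anticyclotomic $\Z_p$-extension of $K$ is recorded as known in \cite[\S1]{KuL}, with reference to \cite[Theorems 1.7 and 1.8]{G3}. I cite \cite{R3} and \cite{G3} at second hand, and I claim no novelty for that consequence. The contribution of Theorem \ref{main} is one polynomial threshold for all characters, however they ramify, while the field, the weight and the set of ramified primes all vary. I have not computed $C$.

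\noindent
2. The form of the hypothesis is modelled on the work of Pa\c sol and \c Turca\c s \cite[Theorem 5]{PT}. They treat Dirichlet twists of a fixed newform whose conductor exceeds a power of its radical. The random choice of primes in Step 3 is adapted from their Lemma 9. The truncated M\"obius sum in Case 1 is Chinta's device \cite{C}. The local computation behind (\ref{W}) is the classical evaluation of Gauss sums of prime power modulus, as in \cite{O}.
\end{rems}

\subsection{Varying the type}

Theorem \ref{main} says nothing when $k$ is large compared with $N$. If the conductor grows only at one split prime, this restriction can be removed.

\begin{thm}\label{all}
Fix $K$, a nonzero ideal $\fg$, and an odd prime $p$ that splits in $K$. Consider the Hecke characters $\ph$ of all odd positive types whose conductor divides $\fg p^n$ for some $n$. Only finitely many of them satisfy $L(\frac12,\ph)=0$ without being forced.
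\end{thm}

\begin{proof}
We may assume that $\fg$ is prime to $p$ and that $\OO^\times$ injects into $(\OO/\fg)^\times$. Let $\mathcal G$ be the ray class group modulo $\fg p^\infty$, and let $G\simeq\Z_p^2$ be its quotient by torsion. Fix an embedding $\ov\Q\subset\C_p$. Then $\hat\ph=\ph\Nm^{1/2}$ defines a $p$-adic character of $\mathcal G$.

We use the measure of Katz \cite{K}, as in \cite[Theorem II.4.14]{dS}. It is a measure on $\mathcal G$ with values in the ring of integers $R$ of a complete discretely valued subfield of $\C_p$. The integral of $\hat\ph$ is a nonzero multiple of $L(\frac12,\ov\ph)$; the Euler factors in the interpolation formula do not vanish because $\ph$ is unitary. So this integral vanishes exactly when $L(\frac12,\ph)$ does.

Suppose that $\ph_1,\ph_2,\dots$ are distinct unforced characters with vanishing central value. Define $\vartheta(\fa)=(\alpha/\ov\alpha)^{12(p-1)}$, where $\fa^h=(\alpha)$. This is a Hecke character of type $24h(p-1)$, and it gives a nontrivial character $G\to1+p\Z_p$. After passing to a subsequence and renumbering,
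$$\ph_i=\ph_1x_i,\qquad x_i=\vartheta^{j_i}\xi_i,$$
where $j_i\in\Z$ and $\xi_i$ is a character of $G$ of finite order. Enlarge $R$ to contain the values of $\hat\ph_1$. Multiply the measure by $\hat\ph_1$ and push it forward to $G$. This gives an element $f\in R[[G]]\simeq R[[T_1,T_2]]$ that vanishes at all the $x_i$.

We claim that $f$ vanishes on $x_i\Xi$ for some $i$ and some infinite group $\Xi$ of characters of $G$ of finite order. This is clear if $f=0$.

If infinitely many $\xi_i$ are equal, then infinitely many $x_i$ lie in one coset of the character group of $G/\ker\vartheta\simeq\Z_p$. By Weierstrass preparation $f$ vanishes on this coset, and the claim follows.

Otherwise the order $p^{n_i}$ of $\xi_i$ tends to infinity. Divide $f$ by the largest possible power of a uniformizer. Over any finite extension of $R$, the number of irreducible factors of $f$ is then at most the order of its reduction at the origin. So after enlarging $R$ we may assume that these factors stay irreducible over all finite extensions. One of them, $g$, vanishes at infinitely many $x_i$.

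Fix $a\ge1$. The Galois group of $\mu_{p^\infty}$ over the fraction field of $R$ is open in $\Z_p^\times$, so it contains $1+p^{n_i-a}$ for large $i$. Hence $g(x_i)=0$ implies $g(x_i\xi)=0$, where $\xi=\xi_i^{p^{n_i-a}}$ has order $p^a$. The same $\xi$ occurs for infinitely many $i$. So the irreducible series $g(x)$ and $g(x\xi)$ have infinitely many common zeros.

Two non-associate irreducible series generate an ideal whose quotient ring has dimension at most one, so they have only finitely many common zeros. Therefore the zero set of $g$ is stable under $\xi$. Since $a$ was arbitrary, the claim follows.

Put $\ph=\ph_i$, so that $L(\frac12,\ph\xi)=0$ for all $\xi\in\Xi$. By Theorem \ref{main}, $\ph\xi$ is forced for all but finitely many $\xi\in\Xi$. Choose $\xi,\xi'$ such that $\ph\xi$, $\ph\xi'$ and $\ph\xi\xi'$ are forced. Then $\ph=(\ph\xi)(\ph\xi')/(\ph\xi\xi')$ is self-dual.

Finally we compare $W(\ph)$ with $W(\ph\xi)$. For a self-dual character, the product of the local constants at the two places $v,\ov v$ above $p$ is $\ph_v(-1)$. This is unchanged by $\xi$, which has odd order. Away from $p$ the character $\xi$ is unramified, so it changes each local constant by a root of unity of $p$-power order. Both root numbers are $\pm1$, so they are equal. Thus $\ph$ is forced, which is a contradiction.
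\end{proof}

\begin{rems}
1. Greenberg \cite{G1}, \cite{G2} used the Katz measure to prove nonvanishing as the type varies with the conductor bounded. In Theorem \ref{all} the type and both exponents of the conductor at $p$ are unbounded.

\noindent
2. Intersecting a curve with a translate supplied by Galois conjugation is a familiar idea in the study of torsion points \cite{L}. Versions for $p$-adic power series are due to Monsky \cite{Mo} and Serban \cite{Se}.
\end{rems}

\section{Interpretation}

\subsection{Weierstrass zeta-function}

Let $L\subset\C$ be a lattice. Let $Z(x,L)$ be Hecke's periodic modification of the Weierstrass zeta-function. At division points $x\notin L$ it is the value at $s=\frac12$ of $\sum_{\omega\in L}(\omega+x)^{-1}|\omega+x|^{1-2s}$ (see \cite[Cor.~3.2.24]{K} and \cite[\S1.1]{P}). For $\ph$ of type $1$ it follows that
\begin{equation}\label{Z}
L(\tfrac12,\ov\ph)=\frac1{|\OO^\times|}\sum_{\fb}\ph(\fb)\Nm\fb^{1/2}\sum_{a\in\fb/\fb\ff}\ov{\epsilon(a)}\,Z(a,\fb\ff),
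\end{equation}
where $\fb$ runs over integral representatives of the ideal classes, prime to $\ff$. So Theorem \ref{main} determines, for $N\ge P^C$, which of these character sums of division values vanish.

Polishchuk \cite[Theorem 1]{P} writes $Z(x,L)$ as the difference of two Gaussian series, which are the two terms of a triple product on $\C/L$. Substituting his formula into (\ref{Z}) gives the complex conjugate of (\ref{afe}) with $X=N/\sqrt\Delta$.

In these terms the two cases of the proof have a geometric meaning. The Galois average confines the division points to the $p$-adic curve $\Tr(\beta\log x)=0$. When $M$ is large this curve bends. The series over the lattice is then dominated by the pole of $Z$, and the dual series cancels. When $M$ is small the curve is nearly a line through the origin. Both series then survive, and Steps 2--4 show that they can cancel each other only for a forced character.

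\subsection{Division towers}

Let $E/\Q$ be an elliptic curve of conductor $N_E$ with complex multiplication by an order in $K$. Then $L(E,s)=L(s-\frac12,\ph)$ for a self-dual $\ph$ of type $1$ and level $N_E$. For a character $\chi$ of $\operatorname{Gal}(K^{\rm ab}/K)$ of finite order, let $E(\chi)$ be the $\chi$-eigenspace of $E(K^{\rm ab})\otimes\C$. Let $N_\chi$ be the norm of the conductor of $\chi$, and let $P_\chi$ be the radical of $N_\chi$.

\begin{cor}
There are absolute constants $C'$ and $n$ such that the following hold.

\noindent{\rm (a)} If $\chi$ is not a ring class character and $N_\chi\ge(N_EP_\chi)^{C'}$, then $E(\chi)=0$.

\noindent{\rm (b)} For every prime $p>N_E$, the space $E(K(E[p^\infty]))\otimes\Q$ is spanned by points defined over $K(E[p^n])$ and points defined over ring class fields of $K$.

\noindent{\rm (c)} Let $F$ run over the finite abelian extensions of $K$ that are unramified outside a fixed finite set of primes. Then
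$$\operatorname{rank}E(F)=2\nu(F)+O(1)=\operatorname{ord}_{s=1}L(E/F,s)+O(1),$$
where $\nu(F)$ is the number of ring class characters $\chi$ of $\operatorname{Gal}(F/K)$ with $W(\ph\chi)=-1$.
\end{cor}

\begin{proof}
The character $\ph\chi$ is self-dual exactly when $\chi$ is a ring class character. Its level is at least $N_\chi/N_E$. Take $C'=2C+1$, and suppose that $N_\chi\ge(N_EP_\chi)^{C'}$. Then Theorem \ref{main} applies to $\ph\chi'$ for every conjugate $\chi'$ of $\chi$ over $\Q$.

Let $A$ be the restriction of scalars from $K$ to $\Q$ of the twist of $E$ by the Galois module $\Z[\chi]$. Then
$$A(\Q)\otimes\C\simeq\bigoplus_{\chi'}E(\chi'),\qquad L(A,s)=\prod_{\chi'}L(s-\tfrac12,\ph\chi')\,L(s-\tfrac12,\ov{\ph\chi'}).$$
By Faltings' isogeny theorem, $A$ is isogenous to a product of abelian varieties attached to newforms of weight two. By Theorem \ref{main}, each of these newforms either has nonzero central value, or has trivial nebentypus and a simple central zero.

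In the first case the abelian variety has rank zero (\cite[Corollary 14.3]{Ka}; for CM forms this goes back to Coates--Wiles and Rubin). In the second case its rank equals its dimension (\cite{GZ}, \cite{KL}). So both the rank and the analytic rank of $A$ equal twice the number of $\chi'$ for which $\ph\chi'$ is forced. This gives (a). It also gives (c), where the inequality for $N_\chi$ fails for only finitely many $\chi$.

For (b), let $\chi$ factor through $K(E[p^\infty])$, so that $N_EP_\chi\le p^3$. If $E(\chi)\ne0$ and $\chi$ is not a ring class character, then $N_\chi<p^{3C'}$ by (a). Hence $\chi$ is trivial on $1+p^n\OO_p$, where $n=\lceil3C'\rceil$. The reciprocity map identifies $\OO_p^\times$ with $\operatorname{Gal}(K(E[p^\infty])/K)$, and $1+p^n\OO_p$ with the subgroup fixing $E[p^n]$. So $\chi$ factors through $K(E[p^n])$.
\end{proof}

Mazur's growth number conjecture \cite[\S18]{M} also concerns elliptic curves without complex multiplication by $K$. Their $L$-functions over $K$ have degree four, and the argument given here does not reach them.

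\end{document}
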